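\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\II}{I\hspace{-0.1cm}I}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Convex surfaces with prescribed metric and ideal boundary]{Convex Surfaces in Hyperbolic Space with Prescribed Metric and Ideal Boundary}
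\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every complete conformal metric of curvature $K>-1$ on the disc embeds isometrically in $\HH^3$ as a convex surface spanning any given Jordan curve, and that the boundary correspondence can be prescribed at three points. No further bound on the curvature or on its derivatives is needed. When the curve is of class $C^1$, this normalization determines the embedding. In general it does not: uniqueness fails for a quasi-circle which is piecewise circular away from two points.
\end{abstract}

\maketitle

\section{Introduction}

The Weyl problem asks how far a convex surface is described by its induced metric. For closed surfaces in $\RR^3$ it was settled by the work of Lewy, Cohn-Vossen, Herglotz, Alexandrov, Nirenberg and Pogorelov. In hyperbolic space the answer is the following \cite{Ale,Pog}.

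\begin{theorem}[Alexandrov, Pogorelov]\label{AP}
A smooth metric of curvature $K>-1$ on the sphere has a smooth isometric embedding onto the boundary of a convex body in $\HH^3$. Two such embeddings differ by an isometry of $\HH^3$.
\end{theorem}

For complete discs one also has to specify the behaviour at infinity. Rosenberg and Spruck \cite{RS} constructed convex discs of constant curvature spanning a given Jordan curve. The papers \cite{BDMS,Sch2} prescribe the metric together with conformal gluing data, and leave the curve free. Schlenker \cite[Question 4.9]{Sch1} asked whether every complete conformal metric of curvature $K>-1$ on the disc $\DD$ has a unique isometric embedding spanning a round circle.

Two recent results are the closest to ours. Mesbah \cite[Theorem 1.4]{Mes} obtained existence for an arbitrary Jordan curve, provided that $K$ stays in a compact subset of $(-1,0)$ and has bounded derivatives of all orders. Zhao \cite{Zha1,Zha2}, building on \cite{LW,LLR}, proved existence and uniqueness for all complete planar surfaces of curvature at least $-1$ with countably many ends, when the ideal boundary is made of round discs and points. This answers Schlenker's question. Thus the first result restricts the metric and the second restricts the curve. Here we prescribe both freely.

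\begin{definition}
A metric $h$ on $\DD$ is \emph{admissible} if it is smooth, complete and conformal, and $K_h>-1$. Let $\Omega\subset\partial_\infty\HH^3=\CP$ be a Jordan domain, with boundary $C$ and complement $\Omega^c$. A \emph{realization of $h$ over $\Omega$} is a smooth isometric embedding $V$ of $(\DD,h)$ onto the boundary of a closed convex set $X\subset\HH^3$ with $\partial_\infty X=\Omega^c$, whose Gauss map $\DD\to\Omega$ preserves orientation.
\end{definition}

We will see that every realization extends to a homeomorphism $\partial V:S^1\to C$. Conversely, a smooth isometric embedding with such an extension is proper and locally convex, so it bounds a convex set. The definition therefore only fixes a side of $C$ and an orientation.

\begin{theorem}\label{existence}
Let $h$ be an admissible metric and let $\Omega$ be a Jordan domain. Let $(x_1,x_2,x_3)$ and $(\xi_1,\xi_2,\xi_3)$ be positively ordered triples on $S^1$ and on $C=\partial\Omega$. Then $h$ has a realization $V$ over $\Omega$ such that $\partial V(x_i)=\xi_i$ for $i=1,2,3$.
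\end{theorem}

By Proposition \ref{boundary}, every smooth convex disc spanning $C$ with positive principal curvatures carries an admissible metric. So Theorem \ref{existence} characterizes the induced metrics of these surfaces.

It also answers \cite[Question 1.5]{Mes}, which asks whether there is exactly one surface on each side of $C$. Two realizations with the same image differ by an isometry of $h$. Unless $h$ has constant curvature, these isometries form a proper closed subgroup of $\mathrm{PSL}(2,\RR)$, and there are then uncountably many surfaces on each side. As in the Riemann mapping theorem, the natural uniqueness statement involves the three points.

\begin{theorem}\label{uniqueness}
If $C$ is a regular curve of class $C^1$, then the realization in Theorem \ref{existence} is unique.
\end{theorem}

One would expect the same for every Jordan curve. This is false.

\begin{theorem}\label{failure}
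There is a Jordan domain $\Omega$, bounded by a quasi-circle which is piecewise circular away from two points, and an admissible metric with two distinct realizations over $\Omega$ whose boundary maps agree at three points.
\end{theorem}

We do not consider the anti-de Sitter case of \cite{Mes}. The following also remains open.

\begin{question}
Does three-point uniqueness hold for every Jordan curve when $K_h<0$? For general $h$, what is the weakest regularity of $C$ that implies it?
\end{question}

\section{Outline of the paper}

Section \ref{prelim} contains the preliminaries, including a control of conformal parametrizations near infinity which uses only convexity. Euclidean area bounds were used for a similar purpose by Luo and Wu \cite{LW}.

Theorem \ref{existence} is proved in Section \ref{sec-ex}. From \cite{Sch2} we borrow the approximation by metrics on the sphere, and from \cite{BDMS,Sch2} the way of bounding principal curvatures. The curve is prescribed by a fixed point argument. Related existence results for circle domains are in \cite{HS2}.

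Theorem \ref{uniqueness} is proved in Section \ref{sec-un}, by an argument inspired by the fixed point index of He and Schramm \cite{HS1}. To two realizations we attach a planar map which has non-negative degree, like a difference of holomorphic functions.

Theorem \ref{failure} is proved in Section \ref{sec-no}. We build a self-similar polyhedron along which small bendings decay, and then smooth it.

\section{Preliminaries}\label{prelim}

\subsection{Convex surfaces}

Let $X\subset\HH^3$ be closed and convex. The nearest point retraction $r_X$ extends continuously to $\overline{\HH}{}^3$, and depends continuously on $\overline X$ for the Hausdorff topology \cite{EM}. Suppose that $\partial X$ is smooth, with induced metric $I$ and shape operator $B$. Then $r_X$ is smooth outside $X$, and $\|dr_X\|\le 1/\cosh d(\cdot,X)<1$ there.

The Gauss map $G:\partial X\to\CP\setminus\partial_\infty X$ sends $p$ to the endpoint of the outer normal ray at $p$. It is a diffeomorphism with inverse $r_X$. If $\sigma_p$ is the visual metric from $p$, then at the point $p$
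\begin{equation}\label{gauss}
G^*\sigma_p=I\big((\Id+B)\,\cdot\,,(\Id+B)\,\cdot\,\big)\ge I .
\end{equation}

We use Labourie's compactness theorem \cite[Theorem D]{Lab} in the following form. The bound on the integral of the mean curvature which it requires holds for boundaries of convex sets by \cite[Lemma 3.7]{BDMS}.

\begin{theorem}\label{labourie}
Let $V_n$ be smooth embeddings of a connected surface onto open subsets of boundaries of convex sets in $\HH^3$. Assume that the induced metrics converge smoothly on compact sets to a metric of curvature $K>-1$, and that $V_n(x_0)$ is bounded for some $x_0$. Then a subsequence converges smoothly on compact sets to an isometric immersion.
\end{theorem}

\subsection{Behaviour at infinity}

Fix a Jordan domain $\Omega$. Let $\mathcal X$ be the family of closed convex sets $X$ with smooth boundary and $\partial_\infty X=\Omega^c$. We use the Poincar\'e ball centered at an interior point of the convex hull of $\Omega^c$. In this subsection, lengths and areas are Euclidean.

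\begin{lemma}\label{area}
\begin{enumerate}
\item There are homeomorphisms $\pi_X:\partial X\cup C\to\overline\DD$, for $X\in\mathcal X$, which together with their inverses have a common modulus of continuity.
\item There is a constant $A$ such that $\partial X\cap B(\xi,s)$ has area at most $As^2$, for all $X\in\mathcal X$, $\xi\in C$ and $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Klein model the sets $X$ are convex and contain a fixed ball, so their radial functions are uniformly Lipschitz. Take for $\pi_X$ the radial projection onto $\overline\Omega$, followed by a fixed homeomorphism $\overline\Omega\to\overline\DD$. This proves (1).

The density of $\sigma_p$ at $\zeta$ is $(1-|p|^2)/|p-\zeta|^2$, and $|p-\zeta|\ge1-|p|$. So \eqref{gauss} gives $\|dG^{-1}\|\le2$ for the Euclidean metrics. The outer normal at $p$ makes an acute angle with the outward radial direction, hence $|G(p)-p|\le A'(1-|p|)$ for a universal $A'$. Therefore $G$ maps $\partial X\cap B(\xi,s)$ into $B(\xi,(A'+1)s)$, and (2) follows.
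\end{proof}

\begin{proposition}\label{boundary}
For $X\in\mathcal X$, the surface $\partial X$ is conformally a disc, and every conformal diffeomorphism $V:\DD\to\partial X$ extends to a homeomorphism $\overline\DD\to\partial X\cup C$. Consider a family of such maps, where $X$ may vary.
\begin{enumerate}[(a)]
\item If $V(0)$ stays in a compact subset of $\HH^3$, then the maps $V$ are equicontinuous at the points of $S^1$, and the maps $V^{-1}$ are equicontinuous at the points of $C$.
\item If the images of three fixed points of $S^1$ stay a definite distance apart, then the maps $V$ are equicontinuous at the points of $S^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{area}, conformal maps onto $\partial X$ have uniformly bounded Dirichlet energy. If the source were $\CC$, the length--area inequality would give circles $|z|=r_n\to\infty$ whose images have length tending to $0$. Applying $\pi_X$, we would get Jordan curves of diameter tending to $0$ whose interiors exhaust $\DD$. So the source is $\DD$.

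Let $x\in S^1$ and let $\delta>0$ be small. By the Courant--Lebesgue lemma there is $r\in(\delta,\sqrt\delta)$ such that $V(\DD\cap\partial B(x,r))$ has length $O(|\log\delta|^{-1/2})$. By Lemma \ref{area}(1), one of the two sides of this crosscut has uniformly small diameter and lies close to $C$. That side does not contain $V(0)$, so it is $V(\DD\cap B(x,r))$. This gives the continuous extension, and the first claim of (a). In case (b) the other side has two of the three marked points in its closure, and we conclude in the same way.

Now let $\xi\in C$. By Lemma \ref{area}(1), there is an arc $E_0\subset\partial X$ from $V(0)$ to $C$ which avoids a ball $B(\xi,s_0)$, with $s_0$ uniform in case (a). Given $s<s_0$, any two points of $\partial X$ which are close enough to $\xi$ are joined by an arc $E_1\subset\partial X\cap B(\xi,s)$. Using the density $1/|p-\xi|$ and Lemma \ref{area}(2), the curves from $E_0$ to $E_1$ have modulus $O(1/\log(s_0/s))$. In $\DD$, the curves joining two connected sets of diameters at least $1$ and $\epsilon$ have modulus bounded below in terms of $\epsilon$, by reflection and the classical estimate in the plane \cite{Vai}. Since $V^{-1}(E_0)$ has diameter at least $1$, the diameter of $V^{-1}(E_1)$ tends uniformly to $0$ with $s$. So $V^{-1}$ extends continuously, and the rest of (a) follows.
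\end{proof}

\begin{corollary}\label{compact}
Let $h_n$ and $h$ be admissible, with $h_n\to h$ smoothly on compact sets. Let $V_n$ be realizations of $h_n$ over $\Omega$ which satisfy the hypothesis of (a) or of (b). Then a subsequence converges to a realization of $h$ over $\Omega$, smoothly on compact sets and uniformly on $\overline\DD$.
\end{corollary}

\begin{proof}
The $V_n$ are locally uniformly Lipschitz in $\DD$, so by Proposition \ref{boundary} a subsequence converges uniformly on $\overline\DD$ to a map $V$. The sequence $V_n(0)$ is bounded in $\HH^3$: in case (b), $V$ would otherwise be constant. By Theorem \ref{labourie}, $V|_\DD$ is an isometric immersion and the convergence is smooth.

We may assume that the radial functions of the convex sets converge to that of a convex set $X$. Its radial graph over $\overline\Omega$ is $V(\overline\DD)$. As $V(\DD)\subset\HH^3$ and $V(S^1)\subset C$, we get $\partial_\infty X=\Omega^c$ and $\partial X=V(\DD)$. By invariance of domain, $V$ is a local isometry onto $\partial X$. It is a covering because $h$ is complete, and it is injective because $\partial X$ is simply connected.
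\end{proof}

\section{Existence}\label{sec-ex}

\subsection{Truncation of metrics}

Fix a smooth convex function $\psi$ with $\psi(x)=1$ for $x\le1/2$ and $\psi(x)=x$ for $x\ge2$. For two conformal metrics put
$$g_1\wedge g_2=\frac{g_2}{\psi(g_2/g_1)} .$$
This metric equals $g_1$ where $g_2\ge2g_1$, and equals $g_2$ where $g_1\ge2g_2$.

\begin{lemma}\label{min}
If $K_{g_2}\ge0$, then $K_{g_1\wedge g_2}\ge\min(K_{g_1},0)$.
\end{lemma}

\begin{proof}
The curvature of $|dz|^2/s$ is $\frac12(\Delta s-|\nabla s|^2/s)$. If $g_i=|dz|^2/s_i$, then $g_1\wedge g_2$ corresponds to $s=s_2\psi(x)$, with $x=s_1/s_2$. The functions $\alpha=\psi'(x)$ and $\beta=\psi(x)-x\psi'(x)$ take values in $[0,1]$, and
$$s=\alpha s_1+\beta s_2,\qquad\nabla s=\alpha\nabla s_1+\beta\nabla s_2,\qquad\Delta s\ge\alpha\Delta s_1+\beta\Delta s_2 .$$
The Cauchy--Schwarz inequality now gives $K_{g_1\wedge g_2}\ge\alpha K_{g_1}+\beta K_{g_2}$.
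\end{proof}

Let $h_{-1}$ be the hyperbolic metric of $\DD$. We call an admissible metric \emph{standard} if it is a constant multiple of $h_{-1}$ outside a compact set.

\begin{lemma}\label{standard}
Every admissible metric $h$ is a limit of standard metrics, smoothly on compact sets.
\end{lemma}

\begin{proof}
Let $R>1$. Choose a conformal metric $g$ on $R\DD$ which equals $|dz|^2$ on $\DD$, and equals the hyperbolic metric of $R\DD$ outside a compact set. By Yau's Schwarz lemma \cite{Yau}, $h\ge h_{-1}$. So $h\wedge cg$ equals $cg$ near $S^1$, and extends by $cg$ to $R\DD$. For a large constant $c$, the extension has curvature greater than $-1$ and agrees with $h$ on a given compact set. Pull it back by $z\mapsto Rz$ and let $R\to1$.
\end{proof}

Now fix a standard metric $h$. We normalize $(\xi_1,\xi_2,\xi_3)=(0,1,\infty)$, and denote by $\sigma$ the spherical metric. Let $U$ be a Jordan domain having $(0,1,\infty)$ as a positively ordered boundary triple. Let $R_U:U\to\DD$ be the Riemann map sending this triple to $(x_1,x_2,x_3)$. For $n\ge1$ put
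$$g_{U,n}=R_U^*h\wedge n^2\sigma\ \text{ on }U,\qquad g_{U,n}=n^2\sigma\ \text{ on }\CP\setminus U .$$

\begin{lemma}\label{principal}
The metric $g_{U,n}$ is smooth and has curvature greater than $-1$. The principal curvatures of its embedding in $\HH^3$ are at most a constant $\kappa$ which depends only on $h$.
\end{lemma}

\begin{proof}
Write $R_U^*h=\omega^2\sigma$, and let $d$ be the spherical distance to $\CP\setminus U$. The function $h/h_{-1}$ is constant outside a compact set, and $U$ omits $0,1,\infty$. So Koebe's distortion theorem gives $\omega\asymp1/d$ and $|\nabla^j\log\omega|\le A_jd^{-j}$, with constants depending only on $h$. In particular $g_{U,n}=n^2\sigma$ wherever $nd$ is smaller than a fixed constant, and $g_{U,n}$ is smooth. By Lemma \ref{min}, its curvature is at least $\min(\inf K_h,0)>-1$.

Given $z\in\CP$, rescale the disc with center $z$ and radius $\frac12\max(d(z),1/n)$ to unit size. By the above estimates, the logarithm of the conformal factor of $g_{U,n}$ is then bounded in every $C^j$, independently of $U$, $n$ and $z$. A sequence of points with unbounded principal curvature would thus contradict Theorem \ref{labourie}, applied after moving these points to a fixed point of $\HH^3$.
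\end{proof}

\subsection{A fixed point argument}

Let $\mathcal B$ be the set of continuous Beltrami differentials on $\CP$ of dilatation at most $1+\kappa$. It is a closed ball for the supremum norm. For $\mu\in\mathcal B$, let $w_\mu$ be the quasiconformal homeomorphism with coefficient $\mu$ which fixes $0,1,\infty$.

\begin{lemma}\label{schauder}
For every $n$ there are $\mu\in\mathcal B$ and a convex isometric embedding $F$ of $(\CP,g_{w_\mu(\Omega),n})$ whose Gauss map satisfies $G\circ F\circ w_\mu=\Id$.
\end{lemma}

\begin{proof}
Given $\mu$, Theorem \ref{AP} provides a unique isometric embedding $F$ of $g_{w_\mu(\Omega),n}$ such that $G\circ F$ preserves orientation and fixes $0,1,\infty$. Let $\mathcal T(\mu)$ be the Beltrami differential of $(G\circ F)^{-1}$. It belongs to $\mathcal B$ by \eqref{gauss} and Lemma \ref{principal}.

Let $\mu_j$ be any sequence in $\mathcal B$, and put $U_j=w_{\mu_j}(\Omega)$. Along a subsequence, $w_{\mu_j}$ converges uniformly to a quasiconformal homeomorphism $w$. Put $U=w(\Omega)$. The maps $R_{U_j}\circ w_{\mu_j}:\overline\Omega\to\overline\DD$ are uniformly quasiconformal and normalized at three boundary points, so they subconverge uniformly to a homeomorphism. It follows that $R_{U_j}\to R_U$ on compact subsets of $U$, and hence that $g_{U_j,n}\to g_{U,n}$ smoothly.

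By Theorems \ref{labourie} and \ref{AP}, the normalized embeddings converge smoothly. So $\mathcal T(\mu_j)$ converges uniformly, to a limit determined by $w$. If $\mu_j\to\mu$, then $w=w_\mu$. Thus $\mathcal T$ is continuous and has relatively compact image, and Schauder's theorem gives a fixed point $\mu$. The maps $w_\mu$ and $(G\circ F)^{-1}$ then have the same coefficient and the same normalization, so they coincide.
\end{proof}

\subsection{The proof of Theorem \ref{existence}}

By Lemma \ref{standard} and Corollary \ref{compact}, we may assume that $h$ is standard. Let $w_n$ and $F_n$ be given by Lemma \ref{schauder}, and let $X_n$ be the convex body bounded by the image of $F_n$. Then $r_{X_n}=F_n\circ w_n$ on $\CP$. After extraction, $w_n\to w$ and $X_n\to\overline X$ in $\overline{\HH}{}^3$. Put $U=w(\Omega)$. As in the previous proof, $g_{w_n(\Omega),n}\to R_U^*h$ smoothly on compact subsets of $U$.

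Let $B_1,B_2\subset\Omega$ be disjoint closed discs. The set $r_{X_n}(B_1\cup B_2)$ has bounded hyperbolic diameter, and each $r_{X_n}(B_i)$ has area bounded from below. If this set went to infinity, then one of the $B_i$ would have visual area tending to $0$ as seen from it, contradicting \eqref{gauss}. So Theorem \ref{labourie} applies, and $F_n$ subconverges on $U$ to an isometric immersion $F$. On $\Omega$ we have $r_X=F\circ w$, and in particular $\Omega$ is disjoint from $\overline X$.

Suppose that a closed disc $B$ in the interior of $\Omega^c$ were disjoint from $\overline X$. Then $r_{X_n}(B)$ would stay in a compact set, and would have bounded area by \eqref{gauss}. But its area is $n^2\operatorname{area}_\sigma(w_n(B))\to\infty$. Hence $\partial_\infty X=\Omega^c$, and $\partial X=r_X(\Omega)$.

Therefore
$$V=F\circ R_U^{-1}=r_X\circ(R_U\circ w)^{-1}$$
is an isometric immersion of $(\DD,h)$ onto $\partial X$. It is an embedding by the covering argument of Corollary \ref{compact}. Its Gauss map is $(R_U\circ w)^{-1}$, which preserves orientation. Since $r_X$ is the identity on $C$, we have $\partial V(x_i)=\xi_i$. \qed

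\section{Uniqueness}\label{sec-un}

In this section $V_1\ne V_2$ are two realizations of $h$ over $\Omega$. We denote by $X_i$ their convex sets, by $N_i$ their outer unit normals, and by $\phi_i$ their boundary maps.

\subsection{A map of non-negative degree}

Use upper half-space coordinates in which $\infty\notin\overline\Omega$, and write $V_i=(f_i,t_i)\in\CC\times\RR_{>0}$. Since $\infty$ is an interior point of $\partial_\infty X_i$, the normal $N_i$ points strictly downwards. So $f_i$ is an orientation preserving local diffeomorphism, and the height decreases strictly along each outer normal ray.

Let $g_i(x)\in\CC$ be the horizontal coordinate of the point at height $\min(t_1(x),t_2(x))$ on the outer normal ray from $V_i(x)$. The map $g_i$ is locally Lipschitz. Since $|g_i-f_i|\le t_i$, it extends continuously to $S^1$ by $\phi_i$. For an orientation preserving Euclidean motion $A$ of $\CC$, put
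$$\Theta_A=g_2-A\circ g_1,\qquad\Theta=g_2-g_1 .$$
For $x\in\DD$, we have $\Theta(x)=0$ exactly when one of the points $V_i(x)$ lies on the outer normal ray from the other. This condition does not depend on the coordinates.

\begin{lemma}\label{degree}
Let $U\subset\DD$ be a Jordan domain such that $\Theta_A\neq0$ on $\partial U$. Then the winding number $\deg(\Theta_A,U)$ of $\Theta_A$ along $\partial U$ is non-negative. It is positive if $\Theta_A$ vanishes somewhere in $U$.
\end{lemma}

\begin{proof}
The motion $A$ extends to an isometry of $\HH^3$ which preserves heights. We will not use that the two ideal boundaries coincide, so we may replace $V_1$ by $A\circ V_1$ and assume $A=\Id$.

Suppose that $t_1<t_2$ at a point, and let $\Phi=V_2^{-1}\circ r_{X_2}$. Near this point $\Phi(f_1+\Theta,t_1)=\Id$, so
$$L\circ d\Theta=\Id-d\Phi\circ(df_1,dt_1),$$
where $L$ is the restriction of $d\Phi$ to horizontal vectors. Horizontal translations are isometries, so $(df_1,dt_1)$ is isometric. Since $\|d\Phi\|<1$, the right-hand side has positive determinant. The map $L$ is invertible all along the normal ray, which is never horizontal. At the origin of the ray it is a positive multiple of the adjoint of $df_2$. So $\det L>0$, and $\det d\Theta>0$. By symmetry the same holds where $t_2<t_1$.

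At almost every point of $\{t_1=t_2\}$ we have $dt_1=dt_2$ and $d\Theta=df_2-df_1$. The equality of the induced metrics then gives $df_2=e^{i\theta}df_1$ for some $\theta$. Hence, almost everywhere in $\DD$, either $\det d\Theta>0$ or $d\Theta=0$.

Now $\deg(\Theta,U)=\int_U\chi(\Theta)\det d\Theta$, where $\chi\ge0$ is a bump function of integral $1$, positive at $0$ and supported near $0$. So the degree is non-negative. If it is zero, then $\Theta$ is constant near each of its zeros in $U$. These zeros then form an open and closed subset of $U$, which is empty because $\Theta\ne0$ on $\partial U$.
\end{proof}

\begin{lemma}\label{countable}
The map $\Theta$ has at most countably many zeros in $\DD$.
\end{lemma}

\begin{proof}
Zeros with $t_1\ne t_2$ are isolated, by the previous proof. The other zeros form the set $E=\{V_1=V_2\}$. It suffices to show that $E$ has countably many non-isolated points.

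Let $x$ be one of them. In the hyperboloid model and in normal coordinates at $x$,
$$(V_1-V_2)(y)=(dV_1-dV_2)(y)-\tfrac12\big(\II_1(y,y)N_1-\II_2(y,y)N_2\big)+O(|y|^3).$$
Let $e$ be a limit direction of $E$ at $x$. Then $dV_1(e)=dV_2(e)$, so the two frames differ by a rotation of some angle $\theta$ about this vector. The image of $dV_1-dV_2$ is therefore orthogonal to $N_1-N_2$. Taking the product with $N_1-N_2$, we obtain $(1-\cos\theta)(\II_1(e,e)+\II_2(e,e))=0$. So $dV_1=dV_2$ at $x$.

The function $1/t$ is linear in the hyperboloid model. Hence, for $u_i=1/t_i$, the form $u_ih-\nabla^2u_i=(u_i^2-|\nabla u_i|^2)^{1/2}\II_i$ is positive definite, and $u_i$ solves the Darboux equation
$$\det\nolimits_h(uh-\nabla^2u)=(K_h+1)(u^2-|\nabla u|^2).$$
So $u_1-u_2$ solves a linear elliptic equation with smooth coefficients, and it vanishes at $x$ together with its differential. By the theorem of Hartman and Wintner \cite{HW}, such points are isolated unless $u_1\equiv u_2$. In that case $f_2=A\circ f_1$ for a motion $A$, and $A=\Id$ because $f_1$ and $f_2$ agree to first order at $x$. This contradicts $V_1\ne V_2$.
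\end{proof}

\subsection{The index at the boundary}

Assume now that $C$ has a regular, positively oriented $C^1$ parametrization $c:\RR/\ZZ\to C$, and that $F=\{\phi_1=\phi_2\}\subset S^1$ is not empty. Note that $F\ne S^1$. Otherwise $\Theta-v$ would have degree $0$ on $\DD$ for every $v\neq0$, so that $\Theta\equiv0$ by Lemma \ref{degree}, contrary to Lemma \ref{countable}.

Write $\phi_i=c\circ\varphi_i$, with lifts $\varphi_i$ which agree at a point of $F$. The function $\nu=\varphi_2-\varphi_1$ takes values in $(-1,1)$ and vanishes exactly on $F$. On $S^1$ we have
$$\Theta=\nu T,\qquad T=\int_0^1c'(\varphi_1+s\nu)\,ds .$$
The function $T$ is continuous and does not vanish. Shrinking $\nu$ to $0$ shows that it has the winding number of $c'$, namely $1$. So the line $\RR\Theta$ extends continuously to $S^1$ as $\RR T$.

Let $U\subset\DD$ be a Jordan domain whose boundary is made of finitely many arcs of $S^1$ and closed arcs on which $\Theta\ne0$. We denote by $n(U)\in\ZZ$ the number of half-turns made by this line along $\partial U$. This number is additive, and $n(\DD)=2$. It does not depend on the coordinates, since those with $\infty\notin\overline\Omega$ form a connected family.

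A \emph{window} is such a domain, bounded by an arc $I=[p,q]\subset S^1$ which meets $F$ and by a closed crosscut on which $\Theta\ne0$. Let $\Delta_I$ denote the variation of the argument along $I$. If $U$ is a window and $\Theta_A\neq0$ on $I$, then
\begin{equation}\label{window}
2\pi\deg(\Theta_A,U)=\pi\,n(U)+\Delta_I(\Theta_A/T)+o(1)\qquad\text{as }A\to\Id .
\end{equation}

\begin{lemma}\label{short}
There is $\ell>0$ such that $n(U)\ge1$ for every window whose arc has length less than $\ell$.
\end{lemma}

\begin{proof}
Let $x_0\in I\cap F$. We may assume that $\varphi_i(x_0)=0$ and $c(0)=0$. If $\ell$ is small, we may also assume that $|\arg c'|<\pi/8$ on $\varphi_1(I)\cup\varphi_2(I)$.

For the two translations $A(z)=z\pm i\epsilon$, the paths $\Theta_A/T=\nu\mp i\epsilon/T$ lie in opposite half-planes bounded by $\RR$. Their variations of argument are opposite, up to $o(1)$. By \eqref{window}, $n(U)$ is the sum of the two degrees, so $n(U)\ge0$. Suppose that $n(U)=0$. Then both degrees vanish, so $\nu(p)$ and $\nu(q)$ have the same sign. Exchanging $V_1$ and $V_2$ if necessary, both are positive.

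Take $A(z)=e^{-i\epsilon}(z-c(s))$, with $\epsilon>0$ small, and then $s<0$ small in terms of $\epsilon$. We claim that $\Theta_A\ne0$ on $I$. For $s=0$ the imaginary part of $\Theta_A/T$ vanishes only at $x_0$, because $\phi_1/T$ is within $\pi/4$ of the real axis. So for small $s$ any zero is close to $x_0$. At a zero,
$$c(\varphi_2)-c(0)=e^{-i\epsilon}\big(c(\varphi_1)-c(s)\big).$$
Chords of $c$ close to $0$ make an angle less than $\epsilon/2$ with $\RR c'(0)$, so both sides vanish. Then $\varphi_2=0$ and $\varphi_1=s$, which is impossible. This proves the claim.

The same argument applies uniformly to the curves $u\mapsto(1-\tau)c(u)+\tau u$, for $\tau\in[0,1]$. So, up to $o(1)$, we may compute $\Delta_I(\Theta_A/T)$ with $c(u)=u$. The path is then $\varphi_2-e^{-i\epsilon}(\varphi_1-s)$. It starts near $\nu(p)>0$ in the lower half-plane and ends near $\nu(q)>0$ in the upper half-plane. It crosses $\RR$ only where $\varphi_1=s$, and its value there is $\varphi_2<0$. So its argument varies by $-2\pi+o(1)$. By \eqref{window}, $\deg(\Theta_A,U)=-1$, contrary to Lemma \ref{degree}.
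\end{proof}

\begin{lemma}\label{long}
Let $I_0$ be a component of $F$ which is not a point. Then $n(U)\ge3$ for every window whose arc contains $I_0$ and is close enough to $I_0$.
\end{lemma}

\begin{proof}
We first choose coordinates. Let $\Gamma=\phi_1(I_0)=c([s_-,s_+])$. Let $\vartheta(s,s')$ be a continuous argument of $(c(s')-c(s))/(s'-s)$ on $[s_-,s_+]^2$. It is symmetric. Put
$$D(s)=\vartheta(s_+,s_+)-\vartheta(s_-,s_-)-2\vartheta(s_+,s)+2\vartheta(s_-,s).$$
Then $D(s_-)=-D(s_+)$. So, given a small $\eta>0$, there is $s_0\in(s_-,s_+)$ with $|D(s_0)|<\eta$.

Let $\xi\notin\overline\Omega$ tend to $c(s_0)$ along the outer normal of $C$. The variation of $\arg(z-\xi)$ along $\Gamma$ tends to $-\pi+\vartheta(s_+,s_0)-\vartheta(s_-,s_0)$. In the coordinate $1+2(\xi-c(s_0))/(z-\xi)$, the total turning of $\Gamma$ therefore tends to $2\pi+D(s_0)$. In this coordinate $\Gamma$ tends to the unit circle, and its endpoints tend to $1$. So we may assume that $\Gamma$ is within Hausdorff distance $\eta$ of the unit circle, that its endpoints are within $\eta$ of $1$, and that its total turning is within $\eta$ of $2\pi$.

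Let $L=\RR c'(s_-)$. One of the orthogonal vectors $i\pm1$ is at distance at least $1$ from $L$. So there is an interior point $x_*$ of $I_0$, with $z_*=\phi_1(x_*)$ close to $i$ or $-i$, such that $i(1-z_*)$ is at distance at least $1-\eta$ from $L$. By Lemma \ref{countable}, we can choose $x_j\to x_*$ in $\DD$ with $\epsilon_j=|\Theta(x_j)|>0$ and $\Theta(x_j)/\epsilon_j\to v$. Note that $\epsilon_j\to0$. Put
$$P(z)=v+i\alpha(z-z_*),\qquad A_j(z)=g_2(x_j)+e^{i\alpha\epsilon_j}\big(z-g_1(x_j)\big),$$
where $\alpha=\pm1/10$ is chosen so that $P(1)$ is at distance at least $(1-\eta)/10$ from $L$. Then $\Theta_{A_j}(x_j)=0$ and $A_j^{\pm1}(z)=z\pm\epsilon_jP(z)+o(\epsilon_j)$.

Let $k=P(\phi_1)/T$. Since $|P-v|<1/3$ on $\Gamma$, the argument of $k$ varies by $-2\pi+O(\eta)$ along $I_0$. At the ends of $I_0$ it stays a definite distance away from $\pi\ZZ$. So for small $\eta$, $\Im k$ has the same non-zero sign at both ends. If $I$ is close enough to $I_0$, it has this sign on all of $I\setminus I_0$.

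Along $I$ we have $\Theta_{A_j^{\pm1}}/T=\nu\mp\epsilon_jk+o(\epsilon_j)$. Each of these two paths makes one full clockwise turn along $I_0$, and stays in one half-plane bounded by $\RR$ along $I\setminus I_0$. The two half-planes are opposite. So the two variations of argument add up to $-4\pi+o(1)$, and \eqref{window} gives
$$n(U)-2=\deg(\Theta_{A_j},U)+\deg(\Theta_{A_j^{-1}},U)$$
for large $j$. Since $x_j\in U$, the right-hand side is positive by Lemma \ref{degree}.
\end{proof}

\subsection{The proof of Theorem \ref{uniqueness}}

Suppose that $F$ contains three points. Only finitely many components of $F$ have length at least $\ell/3$. So we can cover $F$ by finitely many disjoint closed arcs with endpoints outside $F$, each of which satisfies the hypothesis of Lemma \ref{short} or of Lemma \ref{long}. If some component of $F$ is not a point, we take at least one arc of the second kind. Otherwise we take at least three arcs.

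By Lemma \ref{countable}, these arcs bound windows $U_1,\dots,U_m$ with disjoint closures. In both cases $\sum n(U_j)\ge3$. On the boundary of the remaining domain $U_0$ we have $\Theta\neq0$, so $n(U_0)=2\deg(\Theta,U_0)\ge0$. This contradicts $n(\DD)=2$. \qed

\section{Failure of uniqueness}\label{sec-no}

\subsection{A self-similar polyhedron}

We work in the upper half-space. In this section a bar denotes the reflection in the vertical plane over $\RR$. Fix $\lambda<1$ close to $1$, and let $\Lambda$ be the dilation by $\lambda$. All choices below are equivariant under $\Lambda$, and each operation is also performed on the mirror image.

Let $D_k=\lambda^k\{|z-1|<1/2\}$ for $k\in\ZZ$, and let $\Pi_k$ be the plane bounded by $\partial D_k$. The circles $\partial D_{k-1}$ and $\partial D_k$ meet at $c_k$ and $\bar c_k$, with $\Im c_k>0$. The union of the $D_k$ is a Jordan domain. Its boundary consists of $0$, $\infty$, the short arcs $c_kc_{k+1}\subset\partial D_k$, and their mirror images.

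Let $m_k$ be the highest point of the geodesic $c_k\bar c_k=\Pi_{k-1}\cap\Pi_k$. For a point $a_k$ of the arc $c_kc_{k+1}$, the geodesic $a_k\bar a_k$ crosses the segment $m_km_{k+1}$ orthogonally. Let $\delta'$ and $\delta$ be its distances to $m_k$ and to $m_{k+1}$. We choose $a_k$ so that
\begin{equation}\label{delta}
0<\delta<\delta' ,
\end{equation}
and we choose $b_k$ on the open arc $a_kc_{k+1}$. We now enlarge the domain three times.

\begin{enumerate}
\item The plane through $m_k,b_{k-1},a_k$ bounds a disc $E_k$ containing $c_k$, which we add. For $\lambda$ close to $1$ this plane is close to $\Pi_k$, and the effect is to attach the thin curvilinear triangle $b_{k-1}c_ka_k$. These triangles are pairwise disjoint.

\item Fix $u_k$ on the new boundary arc $b_{k-1}a_k$, close to $a_k$. Then let $\rho>0$ be small. Let $p_k$ be the point at height $\rho\lambda^k$ on the ray $m_ka_k$. Let $q_k$ be the point of the arc $a_kb_k$ at distance $\rho\lambda^k$ from $a_k$. The plane through $p_k,u_k,q_k$ bounds a disc containing $a_k$, which we add. As $\rho\to0$, it tends to the small disc externally tangent to $D_k$ at $a_k$ whose boundary passes through $u_k$. So the effect is to replace the boundary path $u_ka_kq_k$ by one circular arc.

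\item The upper part of the boundary now consists of the arcs $b_{k-1}u_k$, $u_kq_k$ and $q_kb_k$, which meet at non-zero angles. We bend each arc very slightly outwards, keeping it circular and keeping its endpoints. This adds one more disc for each arc.
\end{enumerate}

Let $\Omega$ be the resulting Jordan domain. Its boundary $C$ is invariant under $\Lambda$ and has six circular arcs in each period, meeting at non-zero angles. In particular it is a quasi-circle.

Remove from $\HH^3$ the open half-spaces over all these discs, and call the resulting convex polyhedron $X_\ZZ$. Its finite vertices form the sets $P_k=\{m_k,p_k,\bar p_k\}$. Its faces are half-planes coming from the third step, the strictly convex polygons
$$F_k=m_k\,p_k\,q_k\,b_k\,m_{k+1}\,\bar b_k\,\bar q_k\,\bar p_k\subset\Pi_k,\qquad m_k\,b_{k-1}\,u_k\,p_k,\qquad p_k\,u_k\,q_k,$$
and the mirror images of the last two.

For an interval $J\subset\ZZ$, let $X_J$ be the convex hull of $\Omega^c$ and of the $P_k$ with $k\in J$. When $J=(-\infty,N]$, the faces around the finite vertices of $X_J$ are those listed above, except that $F_N$ loses the vertex $m_{N+1}$.

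\begin{proposition}\label{rigid}
If $\rho$ is small enough, there is $\epsilon_0>0$ with the following property. Let $J=\ZZ$ or $J=(-\infty,N]$. Let $X'$ be a closed convex set with $\partial_\infty X'=\Omega^c$, and let $W:\partial X_J\to\partial X'$ be an intrinsic isometry. If $W$ moves each finite vertex by at most $\epsilon_0$, then it fixes each finite vertex.
\end{proposition}

\begin{proof}
Write $W(p)=\exp_pZ(p)$ for each finite vertex $p$, and let $\epsilon=\sup|Z(p)|\le\epsilon_0$.

\emph{Step 1: the shape of $X'$.} Away from the points $W(p)$, the surface $\partial X'$ is locally isometric to $\HH^2$. By the Gauss equation for general convex surfaces \cite{Ale,Pog}, it has no extrinsic curvature there. So it has no extreme point there, since an extreme point lies in arbitrarily small caps, and caps have positive extrinsic curvature. Hence $X'$ is the convex hull of $\Omega^c$ and of the points $W(p)$.

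Let $F$ be a face of $X_J$ with a finite vertex. The finite vertices outside $F$ are at a definite distance from its plane. By the third step of the construction, the boundary circle of this plane meets $\Omega^c$ only at the ideal vertices of $F$, and the arcs of $C$ at these points are transverse to it. So if a plane close to that of $F$ has the displaced vertices of $F$ on its inner side, it has all of $X'$ on its inner side.

It follows that, for small $\epsilon_0$, the surface $\partial X'$ contains a polygon with these displaced vertices, possibly bent along some diagonals. Its triangles are tilted by $O(\epsilon)$. So its intrinsic angles, and the lengths of its finite diagonals, agree up to $O(\epsilon^2)$ with those measured in $\HH^3$.

The segment joining two finite vertices of $F$ is a shortest path. Its image under $W$ is a shortest path which stays close to it and is radial near its two ends. It is therefore the corresponding side or intrinsic diagonal of the bent polygon. Since $W$ preserves lengths and angles, the following quantities, measured in $\HH^3$, have first variation $O(\epsilon^2)$ under $Z$:
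\begin{enumerate}[(i)]
\item the distances between the finite vertices of $F_k$;
\item the sum of the three angles at $p_k$ between the directions of $m_k$, $u_k$ and $q_k$;
\item the sum of the angles $\angle\, m_{k-1}m_kb_{k-1}$ and $\angle\, b_{k-1}m_kp_k$.
\end{enumerate}
The same holds for the mirror images of (ii) and (iii). By (i), there is a Killing field $v_k$ of $\Pi_k$ which agrees, up to $O(\epsilon^2)$, with the tangential part of $Z$ at the finite vertices of $F_k$. The constants in this step depend on $\rho$, but not on $k$ or $J$.

\emph{Step 2: the vertices $p_k$.} When dealing with the index $k$ we rescale by $\Lambda^{-k}$. Then $p_k=(z,\rho)$ with $z=a_k+O(\rho^2)$. Write $Z(p_k)=(w_k,\rho y_k)$ and $Z(\bar p_k)=(w_k',\rho y_k')$ in Euclidean coordinates, and put
$$M=\sup_{k\in J}\big(|Z(m_k)|+|w_k|+|y_k|+|w_k'|+|y_k'|\big).$$
From now on the constants do not depend on $\rho$. For fixed $\rho$, $M$ is comparable to $\epsilon$. We take $\epsilon_0$ so small that all the errors from Step 1 are at most $\rho M$. It suffices to prove that $M=O(\rho M)$.

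The direction from $p_k$ to an ideal point $\xi$ has stereographic coordinate $\rho/(\xi-z)$. The directions of $m_k$ and $u_k$ have coordinates $O(\rho)$, with variations $O(\rho M)$. Let $\mathbf t$ be the unit tangent to $\partial D_k$ at $a_k$ which points towards $q_k$, so that $q_k-z=\rho\mathbf t+O(\rho^2)$. The direction of $q_k$ has a coordinate $\zeta$ with
$$|\zeta|=1+O(\rho),\qquad\dot\zeta/\zeta=y_k+\frac{w_k}{q_k-z}.$$
The quantity (ii) is the perimeter of the spherical triangle formed by these three directions. Its gradient with respect to $\zeta$ is twice the unit radial vector, up to $O(\rho)$. So (ii) gives $\Re(\dot\zeta/\zeta)=O(M)$, that is,
\begin{equation}\label{normal}
\Re(w_k/\mathbf t)=O(\rho M).
\end{equation}

The tangent plane to $\Pi_k$ at $p_k$ makes an angle $O(\rho)$ with the vertical plane in the direction $\mathbf t$. So \eqref{normal} shows that $v_k(p_k)$ has Euclidean norm $O(\rho M)$. Also $v_k(m_k)=O(M)$. A Killing field of $\Pi_k$ which vanishes at $m_k$ and at $a_k$ is zero, so $v_k=O(M)$. It follows that $v_k(a_k)=O(\rho M)$, and likewise $v_k(\bar a_k)=O(\rho M)$. Hence, up to $O(\rho M)$, the field $v_k$ is a translation along $a_k\bar a_k$, with some speed $\tau_k=O(M)$.

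\emph{Step 3: contraction.} The geodesic $c_k\bar c_k$ lies in both $\Pi_{k-1}$ and $\Pi_k$. Computing the component of $Z(m_k)$ along it in these two planes, we find
$$\tau_k\cosh\delta'=\tau_{k-1}\cosh\delta+O(\rho M).$$
The $\tau_k$ are bounded and $J$ has no smallest element. So \eqref{delta} gives $\sup|\tau_k|=O(\rho M)$. Thus $v_k=O(\rho M)$ for all $k$. As $\Pi_{k-1}$ and $\Pi_k$ are transverse, we also get $Z(m_k)=O(\rho M)$.

The first angle in (iii) therefore has variation $O(\rho M)$, and so does the second. The endpoint $a_k$ of the ray from $m_k$ through $p_k$ moves with velocity $w_k+O(\rho M)$. So the component of $w_k$ tangent to $\partial E_k$ is $O(\rho M)$. The circles $\partial E_k$ and $\partial D_k$ are transverse at $a_k$, so \eqref{normal} gives $w_k=O(\rho M)$. Finally, the variation of $d(m_k,p_k)$ is $-y_k+O(\rho M)$, so $y_k=O(\rho M)$ by (i). The same holds for $w_k'$ and $y_k'$. Hence $M=O(\rho M)$, and $M=0$ if $\rho$ is small.
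\end{proof}

We fix such $\rho$ and $\epsilon_0$.

\subsection{Smoothing}

Let $f=\sinh d(\cdot,X_J)$. Following Greene and Wu \cite{GW}, let $f^\eta(p)$ be the average of $f(\exp_pv)$ against a smooth radial probability density supported in $|v|\le\eta^2$. For small $\eta$, put $Y_J^\eta=\{f^\eta\le\eta\}$. This set lies between the neighborhoods of $X_J$ of radii $\eta/2$ and $2\eta$.

The function $f$ is a supremum of functions $l$ which are linear in the hyperboloid model, and these satisfy $\nabla^2l=l\,g_{\HH^3}$. If $v$ is parallel along a unit speed geodesic $\gamma$ and $|v|\le\eta^2$, then the curve $\exp_\gamma v$ has speed at least $1$ and acceleration $O(\eta^2)$. So where $d(\cdot,X_J)\in[\eta/4,4\eta]$, the Hessian of $f^\eta$ is at least $\eta/4-O(\eta^2)>0$. It follows that $Y_J^\eta$ belongs to $\mathcal X$ and that its boundary has positive principal curvatures.

Let $U:\DD\to\partial Y_J^\eta$ be a positively oriented conformal parametrization, given by Proposition \ref{boundary}. It is a realization of an admissible metric. A \emph{bending} of $\partial Y_J^\eta$ is a map $W=V\circ U^{-1}$, where $V$ is any realization of the same metric over $\Omega$. It extends to a homeomorphism of $C$.

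Choose, equivariantly, an outer normal ray of $X_\ZZ$ at each finite vertex $p$. For $k\in J$ and $p\in P_k$, let $\hat p$ be the point where this ray meets $\partial Y_J^\eta$. Put
$$e_k(W)=\max_{p\in P_k}d(W(\hat p),\hat p).$$

\begin{lemma}\label{trap}
There are $\eta>0$ and $k_0$ such that the following holds for every $N$. If a bending $W$ of $\partial Y^\eta_{[0,N]}$ satisfies $\max_ke_k(W)=\epsilon_0$, then this maximum is attained only for $k<k_0$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta_j\to0$ and such bendings $W_j$, with the maximum attained at indices $k_j\to\infty$. Conjugate them by $\Lambda^{-k_j}$. They become bendings of $\partial Y_j$, where $Y_j=Y_{J_j}^{\eta_j}$, and $e_0(W_j)=\epsilon_0$. After extraction, $J_j$ converges to an interval $J\ni0$ as in Proposition \ref{rigid}. Then $Y_j\to X_J$, and we may assume that the convex sets bounded by $W_j(\partial Y_j)$ converge to a convex set $X'$.

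Choose $U_j$ with $U_j(0)=\hat m_0$. Proposition \ref{boundary}(a) applies to $U_j$ and to $W_j\circ U_j$. So $W_j$ sends points close to $C$ to points close to $C$, uniformly in $j$. The other points of $\partial Y_j$ are at bounded intrinsic distance from $\hat m_0$, so their images stay in a compact subset of $\HH^3$. Hence the surfaces $W_j(\partial Y_j)$ do not accumulate on $\Omega$, and $\partial_\infty X'=\Omega^c$.

The intrinsic distances of converging convex surfaces converge locally uniformly \cite{Ale}. So $W_j$ subconverges to an isometry from $\partial X_J$ onto $\partial X'$. It moves each finite vertex by at most $\epsilon_0$, and one of them by exactly $\epsilon_0$. This contradicts Proposition \ref{rigid}.
\end{proof}

\subsection{The proof of Theorem \ref{failure}}

Suppose that, over this domain $\Omega$, the realization in Theorem \ref{existence} is unique for every admissible metric and every normalization. Fix $\eta$ and $k_0$ as in Lemma \ref{trap}, and fix two points $\xi_1,\xi_2\in C\setminus\{0\}$.

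Let $N\ge0$, and let $\xi$ vary in the component of $C\setminus\{\xi_1,\xi_2\}$ which contains $0$. By Theorem \ref{existence} and our assumption, there is exactly one bending $W_\xi$ of $\partial Y^\eta_{[0,N]}$ which fixes $\xi_1$ and $\xi_2$ and sends $0$ to $\xi$. By uniqueness and Corollary \ref{compact}, it depends continuously on $\xi$, and it is the identity for $\xi=0$.

As $\xi\to\xi_1$, the maps $W_\xi^{-1}$ are not equicontinuous on $C$. So $e_0(W_\xi)$ is unbounded, by Proposition \ref{boundary}(a). Hence one of these bendings, which we call $W^N$, satisfies $\max_ke_k(W^N)=\epsilon_0$. By Lemma \ref{trap}, the maximum is attained at some $k<k_0$.

Let $N\to\infty$. The surfaces $\partial Y^\eta_{[0,N]}$ converge smoothly on compact sets to $\partial Y^\eta_{[0,\infty)}$. Normalize their conformal parametrizations by $U(0)=\hat m_0$. By Proposition \ref{boundary}(a), these maps and their inverses send compact sets into fixed compact sets. So they subconverge, smoothly on compact sets and uniformly on $\overline\DD$, to a conformal parametrization of the limit. By Corollary \ref{compact}, $W^N$ subconverges to a bending $W$ of $\partial Y^\eta_{[0,\infty)}$.

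This bending fixes $\xi_1$ and $\xi_2$. It is not the identity, because $e_k(W)=\epsilon_0$ for some $k<k_0$. The points $\hat m_k$ tend to $0$ as $k\to\infty$, and $W$ moves each of them by at most $\epsilon_0$. So $W$ also fixes $0$. Thus $U$ and $W\circ U$ are distinct realizations of the same metric whose boundary maps agree at three points, contrary to our assumption. \qed

\begin{thebibliography}{BDMS21}

\bibitem[Ale06]{Ale} A.~D. Alexandrov, \emph{Selected works, Part II: Intrinsic geometry of convex surfaces}, Chapman \& Hall/CRC, 2006.

\bibitem[BDMS21]{BDMS} F.~Bonsante, J.~Danciger, S.~Maloni and J.-M. Schlenker, \emph{The induced metric on the boundary of the convex hull of a quasicircle in hyperbolic and anti-de Sitter geometry}, Geom. Topol. 25 (2021), 2827--2911.

\bibitem[EM87]{EM} D.~B.~A. Epstein and A.~Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, in: Analytical and geometric aspects of hyperbolic space, London Math. Soc. Lecture Note Ser. 111, 1987, 113--253.

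\bibitem[GW79]{GW} R.~E. Greene and H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 47--84.

\bibitem[HS93]{HS1} Z.-X. He and O.~Schramm, \emph{Fixed points, Koebe uniformization and circle packings}, Ann. of Math. 137 (1993), 369--406.

\bibitem[HS95]{HS2} Z.-X. He and O.~Schramm, \emph{The inverse Riemann mapping theorem for relative circle domains}, Pacific J. Math. 171 (1995), 157--165.

\bibitem[HW53]{HW} P.~Hartman and A.~Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953), 449--476.

\bibitem[Lab89]{Lab} F.~Labourie, \emph{Immersions isom\'etriques elliptiques et courbes pseudo-holomorphes}, J. Differential Geom. 30 (1989), 395--424.

\bibitem[LLR26]{LLR} F.~Luo, Y.~Luo and Z.~Rao, \emph{A rigidity theorem for convex sets in hyperbolic 3-space}, arXiv:2602.23558.

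\bibitem[LW19]{LW} F.~Luo and T.~Wu, \emph{Koebe conjecture and the Weyl problem for convex surfaces in hyperbolic 3-space}, arXiv:1910.08001.

\bibitem[Mes25]{Mes} A.~Mesbah, \emph{Embedded convex surfaces in hyperbolic and anti-de Sitter spaces}, arXiv:2510.20173.

\bibitem[Pog73]{Pog} A.~V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Transl. Math. Monogr. 35, Amer. Math. Soc., 1973.

\bibitem[RS94]{RS} H.~Rosenberg and J.~Spruck, \emph{On the existence of convex hypersurfaces of constant Gauss curvature in hyperbolic space}, J. Differential Geom. 40 (1994), 379--409.

\bibitem[Sch20]{Sch1} J.-M. Schlenker, \emph{On the Weyl problem for complete surfaces in the hyperbolic and anti-de Sitter spaces}, arXiv:2012.14754.

\bibitem[Sch21]{Sch2} J.-M. Schlenker, \emph{The Weyl problem for unbounded convex domains in $\HH^3$}, arXiv:2106.02101.

\bibitem[V\"ai71]{Vai} J.~V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

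\bibitem[Yau78]{Yau} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978), 197--203.

\bibitem[Zha26a]{Zha1} X.~Zhao, \emph{Rigidity theorems for the Weyl problem of convex surfaces in hyperbolic 3-space}, arXiv:2606.15402.

\bibitem[Zha26b]{Zha2} X.~Zhao, \emph{The Weyl problem for planar $\mathrm{CBB}(-1)$ surfaces in hyperbolic 3-space}, arXiv:2610.35744.

\end{thebibliography}

\end{document}
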